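\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\varepsilon}

\title{On values of polynomials in cosets of multiplicative subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
Annotation.
\end{center}

{\it\small
Let $R$ be a proper multiplicative subgroup of $\F_p$, and let $B\subseteq\F_p$ be any set with
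$p^{\eps}\le |B|\le\sqrt p$. We prove that only $O(p^{e/2+\eps}|B|^{-1/2})$ monic squarefree
polynomials of a fixed degree $e$ send every point of $B$ into a prescribed coset of $R$.
In each degree this saves a power of $p$ over the bound given by Weil's theorem. As an application,
we show that the Frobenius traces of a hyperelliptic curve branched at a random subset of $B$
obey the same Gaussian law as the traces of a large random symplectic matrix.
}

\section{Introduction.}

Let $p$ be a prime and let $R$ be a proper subgroup of $\F_p^*$. A basic question about the additive
structure of $R$ is how many points several shifts of $R$ can share. For two shifts, Garcia and
Voloch \cite{GV} obtained the bound $4|R|^{2/3}$ when $|R|$ is below about $p^{3/4}$.
Heath-Brown and Konyagin \cite{HBK} reproved it by the method of Stepanov \cite{St}.
For $k+1$ shifts, Shkredov and Vyugin \cite{SV} obtained $O_k(|R|^{1/2+\alpha_k})$ in the range
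$|R|\ll_k p^{1-\beta_k}$, where $\alpha_k,\beta_k\to0$. Later work treats a large set of shifts.
If $A+B\subseteq R$, then $|A||B|\le|R|$ by Hanson and Petridis \cite{HP}, and
$\min\{|A|,|B|\}<10|R|^{2/5}$ by a recent theorem of Cochrane \cite{Co}.

A common point $a$ of the shifts $R+b$, $b\in B$, is the same thing as a linear polynomial $X-a$
which maps $B$ into the coset $-R$. We consider this problem in every degree.
Given $B\subseteq\F_p$ and nonzero residues $\xi_b$, $b\in B$, put
$$
 \N_e=\#\{g\in\F_p[X]\ \text{monic and squarefree}:\ \deg g=e,\ \ g(b)\in\xi_bR\ \text{ for all } b\in B\}.
$$
Once $|B|\ge e\log p$, Weil's theorem gives
\begin{equation}\label{weil}
 \N_e\ll_e p^{e/2}\log^e p .
\end{equation}
If $|B|$ exceeds a large multiple of $\sqrt p$, a second moment argument gives $\N_e\ll_e p/|B|$.
For smaller sets the exponent in \eqref{weil} cannot be lowered by an argument valid in all finite
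fields. Indeed, let $q$ be an odd square and let $B$ be at most half of $\F_{\sqrt q}$.
Then a positive proportion of the $q^{e/2}$ monic polynomials of degree $e$ over this subfield are
squarefree and take only nonzero square values of $\F_q$ on $B$.
Our main result says that over a prime field the exponent can be lowered, for every $e$ and with no
assumption on the structure of $B$.

\begin{theorem}\label{main}
Let $e\ge1$, $\eps>0$, and let $R\subset\F_p^*$ be a proper subgroup. Suppose that
$p^{\eps}\le|B|\le\sqrt p$. Then, for all choices of the $\xi_b$,
$$
 \N_e\ll_{e,\eps}\frac{p^{e/2+\eps}}{|B|^{1/2}}\quad\text{if $e$ is odd},\qquad\qquad
 \N_e\ll_{e,\eps}\frac{p^{e/2+\eps}}{|B|}\quad\text{if $e$ is even}.
$$
\end{theorem}

For irreducible $g$ this is a statement on additive shifts in the field $\F_q$, $q=p^e$.
For instance, only $O(q^{1/2}p^{\eps}|B|^{-1/2})$ elements $x$ generating the field $\F_q$ have
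$x+b$ square for all $b\in B$. In degree one the proof also gives a bound in terms of $|R|$.

\begin{corollary}\label{shifts}
If $R$ is a proper subgroup of $\F_p^*$ and $|B|\ge|R|^{\eps}$, then
$$
 \Bigl|\bigcap_{b\in B}(R+b)\Bigr|\ll_\eps |R|^{1/2+\eps}|B|^{-1/2}.
$$
\end{corollary}

The point of passing $p^{e/2}$ in all degrees is that upper bounds then turn into asymptotic
formulas. Let $\chi_j$ be the quadratic character of $\F_{p^j}$. For $I\subseteq B$ put
$$
 X_j(I)=p^{-j/2}\sum_{x\in\F_{p^j}}\chi_j\Bigl(\prod_{b\in I}(x-b)\Bigr).
$$
The affine curve $y^2=\prod_{b\in I}(x-b)$ has $p^j+p^{j/2}X_j(I)$ points over $\F_{p^j}$.
Let $\Gamma_1,\Gamma_2,\dots$ be independent normal variables, where $\Gamma_j$ has variance $j$,
and has mean $1$ for even $j$ and $0$ for odd $j$.

\begin{theorem}\label{gauss}
Let $B\subseteq\F_p$ be any set with $p^\eps\le|B|\le\sqrt p$, and let $I$ be a uniformly random
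subset of $B$. For all positive integers $j_1,\dots,j_n$ we have
$$
 \E\,X_{j_1}\cdots X_{j_n}=\E\,\Gamma_{j_1}\cdots\Gamma_{j_n}+O_{\eps,j_1,\dots,j_n}(p^{-\eps/4}).
$$
In particular, $(X_1,\dots,X_n)$ converges in distribution to $(\Gamma_1,\dots,\Gamma_n)$ as $p\to\infty$.
\end{theorem}

By Diaconis and Shahshahani \cite{DS}, the $\Gamma_j$ are the limits of $-\operatorname{Tr}U^j$ for
a Haar distributed $U\in USp(2g)$ as $g\to\infty$. For the family of all hyperelliptic curves, the
comparison with $USp(2g)$ is due to Katz and Sarnak \cite{KS}; see also \cite{KR} for $j=1$.
Here the branch points are confined to an arbitrary set. Theorem \ref{gauss} also fails over fields
of square order: if $B$ is a small subset of $\F_{\sqrt q}$, the mean of $X_1$ is at least $1-o(1)$.

\begin{note}
We expect that in fact $\N_e\ll p^{\eps}$, and we do not prove this. Nor do we obtain cancellation in
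the sums $\sum_{a,b}\chi(a+b)$ below the square root, or improve the exponent $2/3$ for two shifts.
\end{note}

The proof uses Stepanov's method and Wronskians, as in \cite{SV}, and it owes several ideas to
Cochrane \cite{Co}. He takes products over pairs $(u,v)\in B^2$ and multiplies them by monomials of
small degree in $u,v$. To exclude a relation among them, he derives many relations from it, extracts
one of low degree, expands at the points of $B$, and applies a Wronskian bound of Guruswami and
Kopparty \cite{GK}. We follow this plan. What we add is an induction which allows any number of
factors and of variables, a choice of multiplicities adapted to the shape of the set being counted,
and a separate argument for a borderline case in even degree. The last of these is in the spirit of
Dyson's lemma \cite{Dy}.

Section \ref{s2} contains auxiliary facts on zeros of polynomials. In Section \ref{s3} we prove the
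linear independence needed for Stepanov's method. Theorem \ref{main} is proved in Section \ref{s4},
and its applications are given in Section \ref{s5}.

We write $\F$ for the algebraic closure of $\F_p$, and $\log$ for the logarithm to base $2$.
The symbol $\partial^\alpha$ denotes an ordinary partial derivative, and $G^{[\alpha]}(a)$ denotes a
Hasse derivative, that is, the coefficient of $(x-a)^\alpha$ in the Taylor expansion of $G$.
For positive reals $J_1,\dots,J_e$ we say that $G$ \emph{vanishes to order} $(J_i)$ at $a$ if
$G^{[\alpha]}(a)=0$ whenever $\alpha_i<J_i$ for all $i$. Equivalently, $G$ lies in the ideal generated
by the powers $(x_i-a_i)^{\lceil J_i\rceil}$. The word \emph{multiplicity} refers to the usual total
order of vanishing. Implied constants may depend on $e$, on $\eps$, and on other fixed parameters.
We may always assume that $p$ is large in terms of these.

\section{Trees and zeros of polynomials.}\label{s2}

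Fix positive integers $j_1,\dots,j_h$ with sum $e$. Let $E\subseteq\F^e$ be the set of points which
consist of $h$ consecutive blocks, where the $\nu$th block has the form
$$
 (\omega,\omega^p,\dots,\omega^{p^{j_\nu-1}}),\qquad \omega\in\F_{p^{j_\nu}}.
$$
A choice of bases of these fields over $\F_p$ gives an invertible linear change of variables which
takes $E$ onto $\F_p^e$.

\begin{definition}
A nonempty set $\T\subseteq E$ is a \emph{tree} with branching $(M_1,\dots,M_h)$ if, for each $\nu$,
the first $\nu-1$ blocks of any point of $\T$ have exactly $M_\nu$ continuations in $\T$ by a
$\nu$th block. The \emph{profile} of $\T$ is the real vector $(n_1,\dots,n_e)$ whose $\nu$th block has
product $M_\nu$ and has the form $(1,\dots,1,n,p,\dots,p)$ with $1\le n\le p$.
Thus $|\T|=\prod M_\nu=\prod n_i$.
\end{definition}

\begin{lemma}\label{tree}
$1)$ Every nonempty $Z\subseteq E$ contains a tree $\T$ with $|\T|\gg|Z|/\log^ep$.\\
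$2)$ A subset of density at least $\delta>0$ in a tree with branching $(M_\nu)$ contains a tree with
branching $(\lceil\delta M_\nu/e\rceil)$.
\end{lemma}

\begin{proof}
For the first part, go through the blocks from the last to the first. At each stage sort the initial
segments into dyadic classes by their number of continuations, keep the class with most points, and
trim it so that these numbers are equal. Each stage loses a factor $O(\log p)$.

For the second part, whenever an initial segment of $\nu-1$ blocks has fewer than $\delta M_\nu/e$
continuations left, delete all points beginning with it. For each $\nu$ this removes less than a
proportion $\delta/e$ of the original tree. So some points survive, and it remains to trim.
\end{proof}

We use the following form of the Schwartz--Zippel lemma \cite{DKSS}. If a nonzero polynomial in $n$
variables over $\F$ has total degree $D$, then its multiplicities at the points of $\F_p^n$ sum to at
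most $Dp^{n-1}$.

\begin{lemma}\label{zeros}
Let $\T$ be a tree with profile $(n_i)$, and let $G\in\F[x_1,\dots,x_e]$ have degree at most $D\ge1$ in
each variable. If $G$ vanishes to order $(5eD/n_i)$ at every point of $\T$, then $G=0$.
\end{lemma}

\begin{proof}
It is enough to treat one block. Indeed, that case shows that each admissible derivative of $G$ in the
first $h-1$ blocks, evaluated at an initial segment of $\T$, is the zero polynomial in the last block.
Induction on $h$ then applies to the coefficients of $G$ with respect to the last block.

If $n_i=1$, the order in $x_i$ exceeds the degree, so we may replace $G$ by any of its coefficients
with respect to $x_i$. If no variables remain, we are done. Otherwise rename them $x_0,\dots,x_l$,
with profile $(n,p,\dots,p)$. The points of $\T$ give $np^l$ distinct points of the curve
$x\mapsto(x,x^p,\dots,x^{p^l})$. Put $J=5eD/p$.

Take $\gamma$ with $\gamma_0=0$ and $\gamma_i<J/2$ for $i\ge1$. The restriction of $G^{[\gamma]}$ to
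the curve has degree at most $2Dp^l$. At each of our points it has a zero of order at least
$\min\{5eD/n,\,pJ/2\}\ge 5eD/(2n)$. Hence the restriction is zero. If $l=0$, this is the claim.
If $l\ge1$, expand $G$ in powers of $x_i-x_0^{p^i}$, $1\le i\le l$. We see that $G$ has multiplicity at
least $J/2$ at every point of the curve. The points with $x\in\F_{p^{l+1}}$ form a linear image of
$\F_p^{l+1}$. If $G\ne0$, the Schwartz--Zippel lemma gives $pJ/2\le eD$, which is false.
\end{proof}

Now take $R$, $B$, $\xi_b$ as in Theorem \ref{main}. Put $g_b(x)=\prod_i(b-x_i)$ and
\begin{equation}\label{defZ}
 Z=\{a\in E:\ \text{the } a_i \text{ are distinct, and } g_b(a)\in\xi_bR \text{ for all } b\in B\}.
\end{equation}
Every polynomial counted by $\N_e$ is $\prod_i(X-a_i)$ for a point $a$ of such a set, with
$j_1,\dots,j_h$ the degrees of its irreducible factors. So it suffices to bound $|Z|$.

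We need Weil's bound on curves \cite{Pe}. Let $X$ be a smooth projective geometrically irreducible
curve of genus $g$ over $\F_p$, and let $\chi$ be a character of $\F_p^*$ of order $\ell$. Suppose that
$\phi\in\F_p(X)$ has $z$ distinct zeros and poles, one of which has order not divisible by $\ell$.
Then the sum of $\chi(\phi(P))$ over the rational points $P$ other than these is $O((g+z)\sqrt p)$.

\begin{lemma}\label{variety}
Let $Y\subseteq\F^e$ be an algebraic set of dimension at most $m$, where $m\ge1$, whose components
have total degree $O(1)$. Then $|Y\cap Z|\ll p^{m-1/2}\log p$.
\end{lemma}

\begin{proof}
Use the $\F_p$-structure on $\F^e$ for which $E$ is the set of rational points. The functions $g_b$ are
products of norms, so they are defined over $\F_p$. A component of dimension at least $2$ can be cut
by the $p$ rational level sets of a nonconstant rational coordinate. So we may suppose that $Y$ is an
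irreducible curve. If it is not defined over $\F_p$, it has $O(1)$ rational points. If $x_i=x_j$ on
$Y$ for some $i\ne j$, it misses $Z$. In the remaining case let $X$ be its smooth projective model,
which has genus $O(1)$.

Some coordinate, say $x_1$, is nonconstant on $X$. It has degree $O(1)$, so it is separable. Outside
$O(1)$ points of $X$, the $x_i$ are finite and distinct and $x_1$ is unramified. Hence for all but
$O(1)$ values of $b$ there is a point $P_b$ at which $g_b$ has a simple zero, and at which every
$g_{b'}$ with $b'\notin\{x_1(P_b),\dots,x_e(P_b)\}$ is finite and nonzero. Put $w=\lceil\log p\rceil$.
Since $|B|\ge p^\eps$, we can choose $b_1,\dots,b_w\in B$ greedily so that $g_{b_j}(P_{b_i})\ne0$ for
$j>i$.

Let $\chi$ be a character of order $\ell\ge2$ which is trivial on $R$. Take $0\le\nu_i<\ell$, not all
zero. If $i$ is the first index with $\nu_i\neq0$, then $\prod_j g_{b_j}^{\nu_j}$ has order $\nu_i$ at
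$P_{b_i}$. So Weil's bound applies to this product. By orthogonality, the conditions
$\chi(g_{b_i})=\chi(\xi_{b_i})$, $i\le w$, hold at $O(\ell^{-w}p+w\sqrt p)$ rational points of $X$.
This proves the lemma.
\end{proof}

\section{On linear independence of a system of derivatives.}\label{s3}

In this section $t\ge1$ is a real number and $T_1,\dots,T_e$ are integers with
\begin{equation}\label{range}
 t\le T_i\le p-t .
\end{equation}
Let $B_1,\dots,B_k\subseteq\F$ be disjoint sets, each of size $\beta$. For $e\le l\le k$ and
$s\in S_l=B_1\times\dots\times B_l$ put
$$
 f_s(X)=\prod_{j=1}^l(X-s_j),\qquad \Psi_s(x_1,\dots,x_e)=\prod_{i=1}^e f_s(x_i)^{T_i}.
$$

\begin{definition}
Property $H_l(\rho;N_1,\dots,N_e)$ means that the functions
$$
 s\longmapsto s_{e+1}^{\gamma_{e+1}}\cdots s_l^{\gamma_l}\,\partial^\alpha\Psi_s,
 \qquad 0\le\gamma_j<\rho,\quad 0\le\alpha_i<N_i,
$$
on $S_l$ are linearly independent over $\F(x_1,\dots,x_e)$.
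\end{definition}

The property is preserved when the parameters decrease. For $l=e$ the parameter $\rho$ plays no role.

\begin{lemma}\label{base}
If $N\le\min\{t,\beta/e\}$, then $H_e(\rho;N,\dots,N)$ holds.
\end{lemma}

\begin{proof}
Let $y=(y_1,\dots,y_e)$ be variables. After multiplication by $\prod_i f_y(x_i)^{N-1}$, each ratio
$\partial^\alpha\Psi_y/\Psi_y$ is a polynomial of degree at most $e(N-1)<\beta$ in each $y_j$. So a linear
relation on $S_e$ is an identity in $y$. The ratio is a product of $e$ factors, the $i$th of which
depends only on $x_i$ and $y$. At $y_i=x_i$ the $i$th factor has a pole of order $\alpha_i$ with
leading coefficient $T_i(T_i-1)\cdots(T_i-\alpha_i+1)\ne0$, and the other factors are regular.
Extracting the highest pole at $y_1=x_1$, then at $y_2=x_2$, and so on, isolates a single term of the
identity. Hence the relation is trivial.
\end{proof}

The next lemma raises one of the orders by a factor of about $\beta/\rho$, at the price of one more
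factor in $f_s$. It is stated for $x_1$ and holds equally for the other variables.

\begin{lemma}\label{step}
Let $e\le l<k$ and $C=2k$. Let $\rho,N,J,N_2,\dots,N_e$ be positive integers such that
\begin{equation}\label{cond}
 8C\rho\le N\le t,\qquad kCJ\le t,\qquad \beta\ge 32k+2C\rho,\qquad \beta N>16kC^2\rho J .
\end{equation}
Then $H_l(C^2\rho;N,C^2N_2,\dots,C^2N_e)$ implies $H_{l+1}(\rho;J,N_2,\dots,N_e)$.
\end{lemma}

\begin{proof}
Write $x=x_1$, $\partial=\partial_1$, $T=T_1$ and $\K=\F(x_2,\dots,x_e)$. We work in the algebra of
formal differential operators over $\F(x_1,\dots,x_e)$, with central variables $y_{e+1},\dots,y_{l+1}$
adjoined. It has no zero divisors, because leading terms multiply. An operator acts on $\Psi_s$ after
the substitution $y_j=s_j$. We use the following remark twice.

\smallskip
$(*)$ Consider a box of monomials $y^\gamma\partial^\alpha$ with at most $k$ sides, and the box which
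is $C$ times larger in each direction. Let $A\ne0$ be supported in the small box. Multiply $A$ on the
left by all monomials whose exponents are at most $C-1$ times the corresponding sides. The products
are linearly independent, they are supported in the large box, and their number is at least
$(1-1/C)^k\ge1/2$ times its size.

\smallskip
Let $\A$ be the $\K$-span of the monomials
$y_{e+1}^{\gamma_{e+1}}\cdots y_l^{\gamma_l}\partial_2^{\alpha_2}\cdots\partial_e^{\alpha_e}$ with
$\gamma_j<C\rho$ and $\alpha_i<CN_i$. Define $\A^+$ in the same way with $C^2$ in place of $C$, and
let $m=\dim\A^+$. Suppose that the conclusion of the lemma is false.

\medskip
\emph{Step 1. A relation of low degree.}
Some nonzero operator supported in the box $(\rho;J,N_2,\dots,N_e)$ annihilates all $\Psi_s$,
$s\in S_{l+1}$. So do its left multiples. Form the matrix with rows indexed by $S_{l+1}$ and columns
indexed by the $n$ monomials of the box $C$ times larger, whose entries are the results of applying the
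monomials to $\Psi_s$. By $(*)$ its rank is at most $n/2$. After division of row $s$ by
$f_s(x)^{T-CJ}$, the entries lie in $\K[x]$ and have degree at most $D=kCJ$. A kernel vector with
entries of degree at most $D$ involves $n(D+1)$ unknowns in $\K$, and a basis of the rows imposes at
most $\frac n2(2D+1)$ conditions. Therefore there is an operator
$$
 L=\sum_{i=0}^{J'}G_i(x,y_{l+1})\,\partial^i,\qquad G_i\in\A[x,y_{l+1}],\qquad G_{J'}\ne0,\qquad J'<CJ,
$$
which annihilates all $\Psi_s$, $s\in S_{l+1}$. Each $G_i$ has degree at most $D$ in $x$ and less than
$C\rho$ in $y_{l+1}$.

\medskip
\emph{Step 2. Most points of $B_{l+1}$ have few gaps.}
For $s\in S_l$ define a polynomial $u_s(x)$, with coefficients in the dual space of $\A^+$, by
$\langle u_s,A\rangle=A\Psi_s$. Let $U$ be the $\K$-span of these polynomials. Call an integer
$0\le j<N/2$ a \emph{gap} at $b\in B_{l+1}$ if there are $A_0,\dots,A_j\in\A$ with $A_j\neq0$ and
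\begin{equation}\label{gap}
 \sum_{i\le j}\langle(\partial^iu_s)(b),A_i\rangle=0\qquad\text{for all } s\in S_l .
\end{equation}
Call $b$ \emph{exceptional} if it has at least $N/4$ gaps. We claim that there are at most $16k$
exceptional points.

By the hypothesis of the lemma, we can choose $Nm$ of the $u_s$ so that the determinant $\Delta(x)$
with rows $(u_s,\partial u_s,\dots,\partial^{N-1}u_s)$ is nonzero. Row $s$ is $f_s(x)^{T-N}$ times a
vector of polynomials of degree at most $kN$. So $\Delta$ has at most $kN^2m$ zeros, counted with
multiplicity, outside $B_1\cup\dots\cup B_l$.

Fix an exceptional $b$. In the span of the chosen $u_s$, take a basis adapted to the filtration by
order of vanishing at $b$, and let $o_1,\dots,o_{Nm}$ be the orders. Each order occurs at most $m$
times. A gap $j$ occurs at most $m/2$ times. Indeed, \eqref{gap} is an identity in $\K$, so we may apply
to it any monomial $A'$ allowed in $(*)$. This replaces each $A_i$ by $A'A_i\in\A^+$. Hence the leading
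coefficient of an element of order $j$ annihilates all $A'A_j$, and these span at least half of $\A^+$.
It follows that
$$
 \sum_i o_i\ \ge\ \sum_{j=1}^N\#\{i:o_i\ge j\}
 \ \ge\ \sum_{j=1}^N\Bigl((N-j)m+\frac m2\,\#\{\text{gaps less than } j\}\Bigr)
 \ \ge\ m\binom N2+\frac{mN^2}{16}.
$$
The order of $\Delta$ at $b$ is at least $\sum o_i-m\binom N2\ge mN^2/16$. The claim follows.

\medskip
\emph{Step 3. The top coefficient of $L$.}
We show that if $b\in B_{l+1}$ is not exceptional, then $G_{J'}(x,b)$ has a zero of order at least
$N/4$ at $x=b$. We may assume that $G_{J'}(x,b)\neq0$. For $s\in S_l$ we have
$\Psi_{(s,b)}=\psi\cdot(x-b)^T\Psi_s$, where $\psi=\prod_{i\ge2}(x_i-b)^{T_i}\in\K^*$. Conjugation by
$\psi$ is a $\K$-linear automorphism of $\A$. Put $\widetilde G_i=\psi^{-1}G_i(x,b)\psi\in\A[x]$. Then
\begin{equation}\label{local}
 \sum_{i\le J'}\bigl\langle\partial^i\bigl((x-b)^Tu\bigr),\widetilde G_i\bigr\rangle=0
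 \qquad\text{for all } u\in U.
\end{equation}
Let $\mu=\min_i(\operatorname{ord}_b\widetilde G_i-i)$, and let $c_i\in\A$ be the coefficient of
$(x-b)^{i+\mu}$ in $\widetilde G_i$. Consider the indicial polynomial
$$
 \pi(z)=\sum_{i\le J'}c_i\,z(z-1)\cdots(z-i+1)\in\A[z].
$$
It is nonzero and has degree at most $J'$. Since $c_i=0$ for $i<-\mu$, it vanishes at the integers
$0\le z<-\mu$.

Let $j<N/2$ be a non-gap. Take any $u\in U$ whose restriction to $\A$ vanishes to order at least $j$ at
$b$. The coefficient of $(x-b)^{T+j+\mu}$ in \eqref{local} gives
$\langle(\partial^ju)(b),\pi(T+j)\rangle=0$. So the functional
$u\mapsto\langle(\partial^ju)(b),\pi(T+j)\rangle$ on $U$ is a sum of functionals
$\langle(\partial^iu)(b),A_i\rangle$ with $i<j$ and $A_i\in\A$. As $j$ is not a gap, $\pi(T+j)=0$.

There are at least $N/4$ non-gaps. By \eqref{range} and \eqref{cond} we have $-\mu\le J'<T$ and
$T+j<p$, so all the roots that we have found are distinct modulo $p$. Thus $\max\{-\mu,0\}+N/4\le J'$,
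and $\operatorname{ord}_b\widetilde G_{J'}\ge J'+\mu\ge N/4$. The same holds for $G_{J'}(x,b)$.

\medskip
\emph{Step 4. A Wronskian.}
Let $G\in\K[x,y_{l+1}]$ be a nonzero coordinate of $G_{J'}$ in a basis of $\A$. Its coefficients with
respect to $y_{l+1}$ span a subspace of $\K[x]$ of dimension at most $C\rho$. This subspace has a basis
of polynomials with distinct degrees, all at most $D<p$. So its Wronskian is nonzero, and has degree at
most $C\rho D$. For all but $16k+C\rho$ points $b\in B_{l+1}$, the polynomial $G(x,b)$ is a nonzero
element of the subspace with a zero of order at least $N/4$ at $b$. At such a point the Wronskian has a
zero of order at least $N/4-C\rho$. Hence
$$
 \frac{\beta N}{16}\le(\beta-16k-C\rho)\Bigl(\frac N4-C\rho\Bigr)\le C\rho D=kC^2\rho J,
$$
contrary to \eqref{cond}.
\end{proof}

\begin{proposition}\label{indep}
Let $0<\eta<1$ and $k=e(1+\lceil2/\eta\rceil)$. Suppose that $t$ is large in terms of $e$ and $\eta$, and
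that $B\subseteq\F$ satisfies $t^\eta\le|B|\le4t$. Put $r=\lceil|B|t^{-\eta}\rceil$, and let
$B_1,\dots,B_k$ be disjoint subsets of $B$ of size $\beta=\lfloor|B|/k\rfloor$.
Then $H_k(r;N_1,\dots,N_e)$ holds with all $N_i\gg_{e,\eta}t$.
\end{proposition}

\begin{proof}
By Lemma \ref{base}, the property holds for $l=e$, with $\rho=C^{2(k-e)}r$ and all orders equal to
$\lfloor\min\{t,\beta/e\}\rfloor\gg|B|$. Apply Lemma \ref{step} exactly $\lceil2/\eta\rceil$ times for
each variable. Each time, replace the current order $N$ of that variable by
$J=\lfloor\min\{t^{\eta/2}N,\,t/(kC)\}\rfloor$. Divide $\rho$ and the other orders by $C^2$, rounding
down. The number of steps is bounded, so throughout we have $|B|\ll N\le t$ and
$\rho\ll|B|t^{-\eta}$. Hence \eqref{cond} holds for large $t$. At the end $\rho=r$ and every order is
$\gg t$.
\end{proof}

\section{The proof of the main result.}\label{s4}

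We first show that the vanishing conditions in Stepanov's method are highly dependent.
Let $y_1,\dots,y_k$ be variables and $f(X)=\prod_j(X-y_j)$. Let $V_\rho$ be the space of polynomials in
$y$ over $\F$ of degree at most $\rho$ in each variable. For any integer $T$ and any $z\in\F$, the
Leibniz rule gives
\begin{equation}\label{absorb}
 (f^T)^{[\alpha]}(z)\in f(z)^{T-r}\,V_r\qquad(0\le\alpha<r).
\end{equation}
Take positive integers $T_i$ and $\tau_i$, $1\le i\le e$. For $0\le\alpha<\tau_i$ put
$$
 Q_{i,\alpha}(z)=f(z)^{\tau_i-T_i}(f^{T_i})^{[\alpha]}(z)
 =\sum_{\alpha_1+\dots+\alpha_k=\alpha}\ \prod_{j=1}^k\binom{T_i}{\alpha_j}(z-y_j)^{\tau_i-\alpha_j}.
$$
This is a polynomial in $z$ and $y$, of degree at most $k\tau_i$ in $z$.

\begin{lemma}\label{span}
Let $\U\subseteq\F[y]$ be spanned by the products $v\prod_iQ_{i,\alpha_i}(a_i)$, where $v\in V_r$,
$\alpha_i<\tau_i$, and $a$ runs over all of $\F^e$. If all $\tau_i\ge r$, then
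$$
 \dim\U\ll_{e,k}r^{k}\prod_i(\tau_i/r)^2 .
$$
\end{lemma}

\begin{proof}
Put $\rho=(e+1)r$ and $m_i=\lceil\tau_i/r\rceil+1$. For $z\in\F^e$ let $\mathcal V(z)$ be spanned by the
products $v\prod_i(f^{T_i})^{[\alpha_i]}(z_i)$ with $v\in V_\rho$ and $\alpha_i<m_ir$. We claim that
\begin{equation}\label{dimV}
 \dim\mathcal V(z)\le(\rho+er+1)^k\prod_i m_i .
\end{equation}
For arbitrary $z_{ij}\in\F$, let $h_i\in\F[y][X]$ be the remainder of $f^{T_i}$ modulo
$\prod_{j\le m_i}(X-z_{ij})^r$. Consider the span of all products of an element of $V_\rho$ and one
coefficient of each $h_i$. If the $z_{ij}$ are distinct, the coefficients of $h_i$ span the same space as
the derivatives of $f^{T_i}$ of order less than $r$ at the points $z_{ij}$. In that case
\eqref{absorb} bounds the dimension by the right side of \eqref{dimV}. The coefficients of $h_i$ depend
polynomially on the $z_{ij}$, and an upper bound on rank is a closed condition. So the bound also holds
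when $z_{ij}=z_i$ for all $j$, and this is \eqref{dimV}.

Next fix sets $W_i\subseteq\F$ of size $\lfloor k\tau_i/r\rfloor+1$. By Hermite interpolation, every value
$Q_{i,\alpha}(a_i)$ is an $\F$-linear combination of the derivatives $Q_{i,\alpha}^{[j]}(z)$ with $j<r$
and $z\in W_i$. By the Leibniz rule and \eqref{absorb}, these derivatives lie in
$$
 f(z)^{\tau_i-T_i-r}\sum_{\alpha'<\tau_i+r}V_r\cdot(f^{T_i})^{[\alpha']}(z).
$$
Thus, inside $\F(y)$, the space $\U$ is contained in the sum of the spaces
$\mathcal V(z)\prod_if(z_i)^{\tau_i-T_i-r}$ over $z\in W_1\times\dots\times W_e$. The lemma now follows
from \eqref{dimV}.
\end{proof}

\begin{proposition}\label{aux}
Let $\eta,k,t,B,r$ be as in Proposition \ref{indep}. There is $0<c=c(e,\eta)\le1$ with the following
property. Let $T_i$ satisfy \eqref{range}, let $\zeta_b\in\F$ for $b\in B$, and let $\tau_i\ge r$ be
integers with
$$
 \tau_1\cdots\tau_e\le c\,(tr)^{e/2}.
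$$
Then there is a nonzero $G\in\F[x_1,\dots,x_e]$ with $\deg_{x_i}G\le kT_i$ which vanishes to order
$(\tau_i)$ at every $a\in(\F\setminus B)^e$ such that
\begin{equation}\label{pattern}
 \prod_i(a_i-b)^{T_i-\tau_i}=\zeta_b\qquad\text{for all } b\in B.
\end{equation}
\end{proposition}

\begin{proof}
Let $S=S_k$ and $\zeta_s=\prod_j\zeta_{s_j}$. Let $\mathcal W\subseteq\F^S$ be spanned by the coefficients,
with respect to $x$, of the vectors $(v(s)\Psi_s(x))_{s\in S}$, $v\in V_r$. The space
$\mathcal W\otimes\F(x)$ contains all the vectors $(v(s)\partial^\alpha\Psi_s)_s$. So
$\dim\mathcal W\gg r^{k-e}t^e$ by Proposition \ref{indep}. By Lemma \ref{span}, the vectors
$(\zeta_su(s))_s$ with $u\in\U$ form a space of dimension $O(c^2r^{k-e}t^e)$. If $c$ is small, some
$\lambda\in\F^S$ is orthogonal to the second space but not to $\mathcal W$. Hence
$$
 G(x)=\sum_{s\in S}\lambda_s\,v(s)\,\Psi_s(x)
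$$
is nonzero for some $v\in V_r$. If $a$ satisfies \eqref{pattern}, then
$\prod_if_s(a_i)^{T_i-\tau_i}=\zeta_s$. Therefore, for $\alpha_i<\tau_i$,
$$
 G^{[\alpha]}(a)=\sum_{s\in S}\lambda_s\,\zeta_s\,v(s)\prod_iQ_{i,\alpha_i}(a_i)\Big|_{y=s}=0.\qedhere
$$
\end{proof}

For the rest of the section we are in the setting of Theorem \ref{main}, and $Z$ is the set
\eqref{defZ}. Take $\eta=\eps/3$ and $t=p/4$, let $k$ and $r$ be as in Proposition \ref{indep}, and put
$d=p/r$. Note that $|B|p^{-\eta}\le r\le\sqrt p$, so that both $r$ and $d$ tend to infinity with $p$.

\begin{corollary}\label{auxZ}
There is a constant $c_1>0$ such that, if
$$
 r\le J_i\le5ekp\qquad\text{and}\qquad J_1\cdots J_e\le c_1(pr)^{e/2},
$$
then some nonzero polynomial of degree at most $kp$ in each variable vanishes to order $(J_i)$ at every
point of $Z$.
\end{corollary}

\begin{proof}
Since $R$ is proper, some multiple $t_0$ of $|R|$ lies between $(p-1)/3$ and $(p-1)/2$. For $a\in Z$ and
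$b\in B$ we have $a_i\neq b$, and $\prod_i(a_i-b)^{t_0}$ equals $\zeta_b=((-1)^e\xi_b)^{t_0}$. Let $\sigma$ be the
cyclic shift within each block, so that $(a_i-b)^p=a_{\sigma(i)}-b$. Put $\kappa=5ek+1$ and
$$
 (u_i,v_i)=\begin{cases}(\lceil J_i\rceil+\kappa,\,0)&\text{if } J_i\le p/10,\\ (0,\,\kappa)&\text{otherwise,}\end{cases}
 \qquad T_i=t_0+u_i,\qquad \tau_i=u_i+pv_i-v_{\sigma^{-1}(i)} .
$$
Then $p/4\le T_i\le3p/4$ and $J_i\le\tau_i\ll J_i$. In the product $\prod_i(a_i-b)^{T_i-\tau_i}$ the
contributions of the $v_i$ cancel, so \eqref{pattern} holds on $Z$. It remains to apply
Proposition \ref{aux}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
By Lemma \ref{tree} it suffices to prove that every tree $\T\subseteq Z$ satisfies
\begin{equation}\label{goal}
 |\T|\ll p^{(e-1)/2}d^{1/2}\quad(e\text{ odd}),\qquad
 |\T|\ll\bigl(p^{e/2-1}d+p^{(e-1)/2}\bigr)\log p\quad(e\text{ even}).
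\end{equation}
Indeed, $d\le p^{1+\eta}/|B|$ and $|B|\le\sqrt p$.

Let $(n_i)$ be the profile of $\T$, and take $J_i=5ekp/\min\{n_i,d\}$. By Lemma \ref{zeros}, the polynomial
of Corollary \ref{auxZ} cannot exist. Hence $\prod J_i>c_1(pr)^{e/2}$, that is,
\begin{equation}\label{trunc}
 \prod_i\min\{n_i,d\}\ll d^{e/2}.
\end{equation}
Call the variable $x_i$ \emph{heavy} if $n_i>d$, and \emph{light} otherwise. Let $m$ be the number of
heavy variables. By \eqref{trunc} we have $m\le e/2$ and $|\T|\ll p^md^{e/2-m}$. If $m<e/2$, this
gives \eqref{goal}.

\medskip
It remains to treat the borderline case $e=2m$. Now \eqref{trunc} shows that the light entries of the
profile are $O(1)$. At the cost of a constant factor we pass to a subtree in which they equal $1$.
We may assume that $|\T|>p^{m-1}d\log p$, so every heavy entry exceeds $d\log p$. By Lemma \ref{tree},
any subset of $\T$ of density at least $1/(4e)$ contains a tree whose heavy entries are $\gg d\log p$.
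Write $\mathbf x$ for the vector of heavy variables. Lemma \ref{zeros} then gives the following.

\smallskip
$(**)$ Let $F(\mathbf x)\ne0$ have degree at most $D\ge1$ in each variable. If $\mu\gg D/d$, then $F$ has
multiplicity at least $\mu$ at less than a proportion $1/(4e)$ of the points of $\T$.

\smallskip
Indeed, the orders which the lemma requires in the heavy variables add up to $O(D/(d\log p))$, which is
less than $\mu$, and $F$ does not depend on the light variables.

We show that on most of $\T$ each light variable $w$ satisfies an equation of bounded degree over the
heavy ones. Apply Corollary \ref{auxZ} with order $r$ in each heavy variable, order $J=p/K$ in $w$, and
order $5ekp$ in the other light variables. This is allowed if $K$ is a large enough constant. In the
other light variables the order exceeds the degree. So, taking a nonzero coefficient with respect to
them, we obtain $G(\mathbf x,w)\ne0$ of degree at most $kp$ in each variable, with
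$$
 G\in\bigl((x_i-a_i)^r\ \text{for heavy } x_i,\ \ (w-a_w)^{\lceil J\rceil}\bigr)\qquad\text{for all } a\in\T .
$$
Let $P_w$ be the product of those irreducible factors of $G$ which involve $w$ and occur with exponent at
least $J/2$. Then $\deg P_w=O(1)$. Let $G_1$ be obtained from $G$ by removing these factors completely.
At each $a\in\T$ with $P_w(a)\ne0$, the polynomial $G_1$ lies in the same ideal as $G$.

Let $Q$ be an irreducible factor of $G_1$ which involves $w$, and let $\nu<J/2$ be its exponent. If
$\partial_wQ\ne0$, then $Q$ does not divide $\partial_w^\nu G_1$. If $\partial_wQ=0$, then
$\deg_wQ\ge p$, and so $\nu\le k$. In that case $\partial_iQ\ne0$ for some heavy $x_i$, since $Q$ is not
a $p$th power, and then $Q$ does not divide $\partial_i^\nu G_1$. Consequently a suitable $\F$-linear
combination $G_2$ of the derivatives $\partial_w^jG_1$, $j<J/2$, and $\partial_i^jG_1$, $j\le k$, is
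coprime to $G_1$ in $\F(\mathbf x)[w]$. At each $a\in\T$ with $P_w(a)\neq0$ we have
$$
 G_1,G_2\in\bigl((x_i-a_i)^{r-k}\ \text{for heavy } x_i,\ \ (w-a_w)^{\lceil J/2\rceil}\bigr).
$$
Consider the map $(A_1,A_2)\mapsto A_1G_1+A_2G_2$, where $\deg_wA_1<kp$ and $\deg_wA_2<\deg_wG_1$, into
polynomials of degree less than $kp+\deg_wG_1$ in $w$. By coprimality its determinant $F(\mathbf x)$ is
nonzero. It has degree at most $D=2k^2p^2$ in each variable. In the basis of powers of $w-a_w$, the first
$\lceil J/2\rceil$ coordinates of every image have multiplicity at least $r-k$ at $a$. Hence $F$ has
multiplicity at least
$$
 (r-k)J/2\gg pr\gg D/d
$$
at every $a\in\T$ with $P_w(a)\ne0$. By $(**)$, these points form less than a proportion $1/(4e)$
of $\T$.

In particular $P_w$ is nonconstant, so it involves $w$. Its leading coefficient $\ell_w(\mathbf x)$ with
respect to $w$ has bounded degree. By $(**)$ with $\mu=1$, it vanishes on less than a proportion $1/(4e)$
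of $\T$. Thus at least half of $\T$ lies in the set
$$
 \{P_w=0\ \text{ and }\ \ell_w\ne0\ \text{ for all light } w\}.
$$
This set has finite fibres over the $m$ heavy variables, so its closure has dimension at most $m$.
By B\'ezout's theorem the closure has bounded degree. Lemma \ref{variety} now gives
$|\T|\ll p^{m-1/2}\log p$. This proves \eqref{goal} and the theorem.
\end{proof}

\section{On shifts and hyperelliptic curves.}\label{s5}

\begin{proof}[\bf Proof of Corollary \ref{shifts}]
We may assume that $\eps<1$, that $|R|$ is large, and that the intersection is nonempty, so that
$|B|\le|R|$. Apply Proposition \ref{aux} with $e=1$, $\eta=\eps$, $t=|R|/2$, $\zeta_b=1$ and
$$
 \tau=\lfloor c\sqrt{tr}\rfloor,\qquad T=|R|+\tau .
$$
Since $r\ll t^{1-\eta}$, we have $r\le\tau\le t$, and hence $t\le T\le3t\le p-t$. We obtain a nonzero
polynomial of degree at most $3kt$ with a zero of order at least $\tau$ at every point of the
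intersection. So there are $O(\sqrt{t/r})$ such points.
\end{proof}

Applied to the two halves of a clique, the corollary shows that the Paley graph of prime order $p$ has
clique number $O(p^{1/3+\eps})$; the exponent in \cite{Co} is $2/5$. The case $e=2$ of
Theorem \ref{main} says that any set of $p^\eps$ shifted Legendre symbols almost always determines the
argument. We write $\chi=\chi_1$.

\begin{corollary}
Let $p^\eps\le|B|\le\sqrt p$. The number of pairs $x\ne x'$ in $\F_p$ with $\chi(x+b)=\chi(x'+b)$ for all
$b\in B$ is $O_\eps(p^{1+\eps}/|B|)$.
\end{corollary}

\begin{proof}
For such a pair none of the symbols is zero. So $(X+x)(X+x')$ is squarefree and maps $B$ into the subgroup
of squares.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{gauss}]
For a monic polynomial $F$ put
$$
 \chi_I(F)=\prod_{b\in I}\chi\bigl((-1)^{\deg F}F(b)\bigr).
$$
This is multiplicative in $F$. Below, $P$ runs over monic irreducible polynomials. Since $\chi_j$ is the
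composition of $\chi$ with the norm, grouping the elements of $\F_{p^j}$ by their minimal polynomials gives
$$
 p^{j/2}X_j=\sum_{\deg P\mid j}\deg P\cdot\chi_I(P)^{j/\deg P}.
$$
The terms with $\deg P\le j/3$ contribute $O(p^{j/3})$. For even $j$, the terms with $\deg P=j/2$
contribute $p^{j/2}(1+O(p^{-1/2}))$, because $\chi_I(P)^2=1$ unless $P=X-b$ with $b\in I$. Hence,
uniformly in $I$,
\begin{equation}\label{XY}
 X_j=\E\,\Gamma_j+Y_j+O(p^{-1/2}),\qquad Y_j=jp^{-j/2}\sum_{\deg P=j}\chi_I(P).
\end{equation}
Put $e=j_1+\dots+j_n$. Then
\begin{equation}\label{moment}
 \E\,Y_{j_1}\cdots Y_{j_n}=j_1\cdots j_n\,p^{-e/2}\sum_{\deg P_i=j_i}\ \prod_{b\in B}\frac{1+\chi((-1)^eF(b))}2,
 \qquad F=P_1\cdots P_n .
\end{equation}
Each product over $B$ lies in $[0,1]$, and each $F$ comes from $O(1)$ tuples. Write $F=gh^2$, where $g$ and
$h$ are monic and $g$ is squarefree.

Suppose first that $e'=\deg g\ge1$. Split $B$ into $e+1$ nearly equal parts. One of them contains no root
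of $F$. If the term of $F$ in \eqref{moment} is nonzero, then $\chi(g(b))=\chi(-1)^e$ on that part. By
Theorem \ref{main}, applied with $\eps/4$, there are $O(p^{e'/2-\eps/4})$ such polynomials $g$. There are
$p^{(e-e')/2}$ choices of $h$. So these terms contribute $O(p^{-\eps/4})$ to \eqref{moment}.

Now suppose that $F$ is a square. The tuples in which some $P_i$ occurs four or more times, or has a root
in $B$, contribute $O(p^{-1/2})$. Each remaining tuple consists of pairs of equal polynomials, and its
product over $B$ equals $1$. There are $(1+O(p^{-1/2}))p^j/j$ monic irreducible polynomials of degree $j$,
so a pair of degree $j$ contributes a factor $j+O(p^{-1/2})$. Therefore
$$
 \E\,Y_{j_1}\cdots Y_{j_n}=\sum_{\text{pairings}}\ \prod_{\{u,v\}}j_u\,\mathbf 1_{j_u=j_v}+O(p^{-\eps/4}),
$$
where the sum is over all partitions of $\{1,\dots,n\}$ into pairs $\{u,v\}$. By Wick's formula, the main
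term is the corresponding moment of the variables $\Gamma_j-\E\,\Gamma_j$. In particular all moments of the
$Y_j$ are bounded, so \eqref{XY} gives the asserted formula. Convergence in distribution follows, since a
Gaussian law is determined by its moments.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Co} A. Cochrane, \emph{Breaking the square-root barrier for Paley cliques and bilinear character
sums}, arXiv:2612.36673.

\bibitem{DS} P. Diaconis, M. Shahshahani, \emph{On the eigenvalues of random matrices},
J. Appl. Probab. 31A (1994), 49--62.

\bibitem{DKSS} Z. Dvir, S. Kopparty, S. Saraf, M. Sudan, \emph{Extensions to the method of multiplicities,
with applications to Kakeya sets and mergers}, SIAM J. Comput. 42 (2013), 2305--2328.

\bibitem{Dy} F. J. Dyson, \emph{The approximation to algebraic numbers by rationals},
Acta Math. 79 (1947), 225--240.

\bibitem{GV} A. Garcia, J. F. Voloch, \emph{Fermat curves over finite fields},
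J. Number Theory 30 (1988), 345--356.

\bibitem{GK} V. Guruswami, S. Kopparty, \emph{Explicit subspace designs},
Combinatorica 36 (2016), 161--185.

\bibitem{HP} B. Hanson, G. Petridis, \emph{Refined estimates concerning sumsets contained in the roots of
unity}, Proc. London Math. Soc. (3) 122 (2021), 353--358.

\bibitem{HBK} D. R. Heath-Brown, S. V. Konyagin, \emph{New bounds for Gauss sums derived from $k$th powers,
and for Heilbronn's exponential sum}, Quart. J. Math. 51 (2000), 221--235.

\bibitem{KS} N. M. Katz, P. Sarnak, \emph{Random matrices, Frobenius eigenvalues, and monodromy},
AMS Colloquium Publications 45, 1999.

\bibitem{KR} P. Kurlberg, Z. Rudnick, \emph{The fluctuations in the number of points on a hyperelliptic
curve over a finite field}, J. Number Theory 129 (2009), 580--587.

\bibitem{Pe} G. I. Perel'muter, \emph{Estimation of a sum along an algebraic curve},
Mat. Zametki 5 (1969), 373--380.

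\bibitem{SV} I. D. Shkredov, I. V. Vyugin, \emph{On additive shifts of multiplicative subgroups},
Sb. Math. 203 (2012), 844--863.

\bibitem{St} S. A. Stepanov, \emph{On the number of points of a hyperelliptic curve over a finite prime
field}, Math. USSR-Izv. 3 (1969), 1103--1114.

\end{thebibliography}

\end{document}
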